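\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}\def\E{\mathbb{E}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}\def\H{\mathbb{H}}
\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}\def\eps{\varepsilon}\def\jj{\mathfrak{j}}
\renewcommand{\d}{\delta}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{KPZ fluctuations for critical Hastings--Levitov aggregation}
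\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hastings--Levitov aggregation is expected to lose stability at the parameter value where it mimics the Eden model. We prove that the Kardar--Parisi--Zhang equation arises at this threshold. More precisely, consider the model ALE$(\alpha,\eta)$ with particle capacity $c\to0$ and regularisation $\sigma=c^{\,b}$, $2/5<b<1/2$, on the line $\alpha+\eta=1-\frac{\pi^2-6}{12}\alpha c/\sigma^2$. Then the rescaled outer boundary of the cluster converges to the Cole--Hopf solution of the KPZ equation. This covers ALE$(0,1)$, and regularised HL$(\alpha)$ at an explicit value of $\alpha$ just below $1$. For ALE$(0,1)$ with $\sigma=c^{2/5}$ the description holds up to macroscopic times, with an additional damping term.
\end{abstract}

\section{Introduction}

We consider clusters grown outside the unit disc by composing random slit maps. For $c>0$, let $\phi_c$ be the conformal map from $\{|z|>1\}$ onto the same domain minus a radial slit attached at $1$, such that $\phi_c(z)/z\to e^c$ at infinity. We call $c$ the capacity of the slit; its length is of order $\sqrt c$.

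Fix $\alpha,\eta\in\R$ and $\sigma>0$, and set $\Phi_0(z)=z$. Given $\Phi_{n-1}$, sample an angle $\Theta_n$ with density proportional to $|\Phi_{n-1}'(e^{\sigma+i\theta})|^{-\eta}$, and put
\[
c_n=c\,|\Phi_{n-1}'(e^{\sigma+i\Theta_n})|^{-\alpha},\qquad
\Phi_n(z)=\Phi_{n-1}\big(e^{i\Theta_n}\phi_{c_n}(e^{-i\Theta_n}z)\big).
\]
The cluster $\cK_n$ is the complement of the range of $\Phi_n$, and $\cp_n=c_1+\dots+c_n$ is its capacity.

This is the \textbf{aggregate Loewner evolution} ALE$(\alpha,\eta)$ of Sola, Turner and Viklund \cite{STV}. For $\eta=0$ it is the model HL$(\alpha)$ of Hastings and Levitov \cite{HL}, regularised at scale $\sigma$. They proposed HL$(2)$ as a version of diffusion-limited aggregation and HL$(1)$ as a version of the Eden model, and predicted a transition from discs to fractal clusters at $\alpha=1$. In the two-parameter family the relevant quantity is $\zeta=\alpha+\eta$.

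\subsection{Main results}

Our aim is to identify the fluctuations of $\cK_n$ at the transition. For HL$(0)$ the cluster is asymptotically a disc \cite{NT} with Gaussian fluctuations \cite{Sil}. Norris, Silvestri and Turner \cite{NST1,NST2} extended both statements to $\zeta\le1$, provided $\sigma$ is not too small. At $\zeta=1$ they obtain the disc for $\sigma\ge c^{1/5-\eps}$ and Gaussian fluctuations for $\sigma\ge c^{1/6-\eps}$. They raise the possibility \cite[Section 1.3]{NST2} that for smaller $\sigma$ the fluctuations are instead of Kardar--Parisi--Zhang (KPZ) type \cite{KPZ}, as is conjectured for the Eden model. We show that this does happen.

Set
\[
\d=\frac{\sqrt{2\pi c}}{\sigma},\qquad m=\frac{\sigma}{\d^4}=\frac{\sigma^5}{4\pi^2c^2},\qquad
L=\frac{2\pi\d^2}{\sigma},\qquad \nu=\frac1{4\pi}\Big(\frac{\pi^2}6-1\Big).
\]
The parameters $\sigma,\alpha,\eta$ may depend on $c$. We assume throughout that, for some fixed $\eps\in(0,1/40]$,
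\begin{equation}\label{H}
\begin{gathered}
c^{1/2-\eps}\le\sigma\le c^{2/5},\qquad |\alpha|\le1/\eps,\qquad
\big|\alpha+\eta-1+\alpha\nu\d^2\big|\le\d^{2+\eps},\\
\text{and either }\ \alpha=0\ \text{ or }\ \sigma\le c^{2/5+\eps}.
\end{gathered}
\end{equation}
Thus $\d\to0$ and $L\to\infty$ as $c\to0$, while $m\le1$. The two main examples are
\[
\text{ALE}(0,1)\qquad\text{and}\qquad \text{HL}(\alpha)\ \text{ with }\ \alpha=1-\frac{\pi^2-6}{12}\,\frac c{\sigma^2}.
\]
Define the rescaled height function
\[
H_c(t,x)=\frac{\log|\Phi_n(e^{\sigma+i\theta})|-\sigma-\cp_n}{\sigma},\qquad
n=\Big\lfloor\frac{mt}c\Big\rfloor,\quad\theta=\frac{2\pi x}L .
\]
We compare it with the solution of
\begin{equation}\label{KPZ}
\partial_t\cH=\partial_x^2\cH+\tfrac12(\partial_x\cH)^2-m\cH+\xi,\qquad \cH(0,\cdot)=0,
\end{equation}
on the circle $\R/L\Z$, where $\xi$ is space-time white noise. We understand \eqref{KPZ} in the Cole--Hopf sense: $\cH=2\log\cZ$, where $\cZ$ is the positive It\^o solution of
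\begin{equation}\label{SHE}
\partial_t\cZ=\partial_x^2\cZ-m\cZ\log\cZ+\tfrac12\cZ\xi,\qquad\cZ(0,\cdot)=1
\end{equation}
(see Lemma \ref{L:SHE}). Write $\overline\cH(t)$ for the spatial average of $\cH(t,\cdot)$.

\begin{theorem}\label{T:main}
Assume \eqref{H} and let $T,N>0$. For $c\le c_0(\eps,T,N)$, the aggregation process can be coupled with $\xi$ so that
\[
\P\Big(\sup_{t\le T}\sup_{x}\big|H_c(t,x)-\big(\cH(t,x)-\overline\cH(t)\big)\big|\le\d^{\eps/5}\Big)\ge1-c^N .
\]
\end{theorem}

For $\sigma=c^{2/5}$ we have $m=1/(4\pi^2)$, and the theorem follows ALE$(0,1)$ until its radius has grown by any given factor. For smaller $\sigma$, the KPZ behaviour sets in before the disc has had time to expand, and the damping disappears. Let $\cH^\infty$ be the Cole--Hopf solution of \eqref{KPZ} on $\R$ with $m=0$, that is, of the usual KPZ equation with flat initial data.

\begin{theorem}\label{T:line}
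Assume \eqref{H} with $\sigma\le c^{2/5+\eps}$. As $c\to0$,
\[
H_c(t,x)\ \longrightarrow\ \cH^\infty(t,x)-\E\,\cH^\infty(t,0)
\]
in law, for locally uniform convergence on $[0,\infty)\times\R$. Consequently, if $t_c\to\infty$ slowly enough, there are constants $b_c$ such that $(H_c(t_c,0)-b_c)/(t_c/32)^{1/3}$ converges to the GOE Tracy--Widom law.
\end{theorem}

\subsection{Geometric consequences and conjectures}

The function $H_c$ describes a level line of $\Phi_n$, but the cluster itself has the same fluctuations. Let
\[
\varrho_n(\theta)=\max\{u:\ ue^{i\theta'}\in\cK_n\text{ for some }|\theta'-\theta|\le\sigma\}
\]
be its outer radius in the direction $\theta$. The angular window $\sigma$ is much smaller than the unit $2\pi/L$ used in $H_c$.

\begin{theorem}\label{T:geometric}
Assume \eqref{H} and let $T,N>0$. For $c$ small enough, with probability at least $1-c^N$, for all $t\le T$ and all $x$,
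\[
\Big|\frac{\log\varrho_n(\theta)-\cp_n}{\sigma}-H_c(t,x)\Big|\le\frac{C}{\sqrt{\log(1/\d)}},
\qquad
\Big|e^{-\cp_n}|\Phi_n'(e^{\sigma+i\theta})|-1\Big|\le\d^{1/2}.
\]
Here $n=\lfloor mt/c\rfloor$, $\theta=2\pi x/L$, and $C$ is an absolute constant.
\end{theorem}

In particular ALE$(0,1)$ with $\sigma=c^{2/5}$ stays asymptotically round, with asymptotically uniform attachment angles, up to macroscopic times. This is beyond the value $\sigma\approx c^{1/3}$ at which a breakdown of uniformity was considered possible in \cite{NST1}.

We conjecture that the transition has a critical window of width $\d^2$: if $\zeta=1+(\lambda-\alpha\nu)\d^2$ with $\lambda$ fixed, the limit should be \eqref{KPZ} with the extra term $\lambda|\partial_x|\cH$. We prove only the case $\lambda=0$. Thus the exact values $(\alpha,\eta)=(1,0)$, for which $\lambda=\nu$, are not covered. Neither is regularisation at the particle scale $\sigma\asymp\sqrt c$.

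\subsection{Other derivations of the KPZ equation}

Bertini and Giacomin \cite{BG} derived the KPZ equation from an exclusion process through an exact Cole--Hopf transform, and Dembo and Tsai \cite{DT} showed that an approximate transform can suffice. Weak universality is also known for stochastic PDEs with a local nonlinearity \cite{HQ,HS}, including the case of Poisson noise \cite{KWX}, and for local lattice growth rules \cite{AC}. Dembo and Yang \cite{DY} obtain a KPZ-type equation for a different model related to Laplacian growth, driven by a single diffusing particle.

These results do not apply here, since both the nonlinearity and the noise depend on the interface through conjugate functions, and no invariant measure is known. We follow the Cole--Hopf route, and correct the transform by the classical normal form device of dividing a symbol by a sum of frequencies (compare \cite{Sha}). To our knowledge, Theorem \ref{T:main} is the first KPZ limit for a model of Hastings--Levitov type.

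\subsection{Heuristic relation to instability}

Berestycki and Silvestri \cite{BS} proved that a single tree of HL$(0)$, grown in isolation, spreads explosively. They interpret the disc limit as a cancellation between trees, and discuss how the feedback through $\Phi_n'$ might affect this picture. At the level of the interface, the cancellation is a nonlocal restoring force proportional to $1-\zeta$. Our results describe what remains when this force is switched off.

The correction $\alpha\nu\d^2$ in \eqref{H} can be understood as follows. Where $|\Phi_n'|\approx e^u$, a smooth interface advances at speed $e^{(1-\zeta)u}$. Microscopic roughness multiplies this by $1+\nu\d^2e^{-\alpha u}$, because the local particle capacity is $ce^{-\alpha u}$. The speed is insensitive to $u$, to first order, when $1-\zeta=\alpha\nu\d^2$. So resizing the particles and reweighting their locations are not interchangeable at this precision. Lemma \ref{L:cancel} is the rigorous form of this computation.

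\subsection{Sketch of proof of Theorem \ref{T:main} and heuristics}

Use logarithmic coordinates with unit of length $\sigma$. As observed in \cite{NST2}, at $\zeta=1$ the linearised dynamics is a heat equation at low frequencies. Keeping quadratic terms, the height should satisfy
\[
\partial_th\approx\text{const}+\partial_x^2h+\tfrac12(\partial_xh)^2+\d\,\xi .
\]
This becomes the KPZ equation on the space scale $\d^{-2}$ and the time scale $\d^{-4}$. The difficulty is that the slope has size $\d$. The neglected quadratic and cubic terms are therefore much larger than $\d^4$, which is all that we can afford.

We replace $e^{h/2}$ by $Z=e^{h/2+B}$, where the small polynomial $B$ in the slope is chosen so that its time derivative cancels these terms. The jumps of $B$ then create a new linear term, comparable to $\d^2|\partial_x|h$, which would survive in the limit. Its coefficient vanishes on the line \eqref{H}. The remaining terms have size $\d^4$, and they average to constants because the slope is close to a Gaussian field. We can then compare $Z$ directly with the solution of \eqref{SHE}.

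\section{Proof of Theorem \ref{T:main}}

Fix $\eps$ and $T$, and let $t_*=(T+1)\d^{-4}$. By \eqref{H}, for small $c$ we have $\sigma\le\d^4$ and $|\alpha|m\le\d^\eps$, and $c$ lies between two powers of $\d$.

Let $\gamma>0$ be small. We write $a\lesssim b$, or $a=O(b)$, if $|a|\le\d^{-C_0\gamma}b$ for all small $c$, where $C_0$ depends only on $T$. This notation absorbs constants and powers of $\log(1/\d)$. It is used finitely many times, and we choose $\gamma$ so that $C_0\gamma\le\eps/100$ every time. The letter $C$ denotes constants independent of $c$. We write $\|\cdot\|_{(q)}$ for the norm of $L^q(\P)$, where $q\ge2$ is fixed but arbitrary; $C_0$ never depends on $q$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability exceeds $1-c^N$ for every $N$ and all small $c$. We pass from moment bounds at fixed points to uniform bounds holding w.o.p., losing a factor $\d^{-\gamma/10}$, by Markov's inequality on a grid whose mesh is a large power of $\d$. Between grid points, fields driven by white noise are controlled by Kolmogorov's criterion. The fields describing the cluster are smooth in space, and w.o.p.\ receive at most $\d^{-\gamma}$ particles per time step.

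We begin with the limiting equation.

\begin{lemma}\label{L:SHE}
Equation \eqref{SHE} has a unique positive continuous solution. For each $\gamma'>0$, w.o.p.\ $|\log\cZ|\le\gamma'\log(1/\d)$ on $[0,T+1]\times\R/L\Z$.
\end{lemma}

\begin{proof}
Let $\cZ^0$ and $\cZ^\infty$ be the solutions with $m=0$ on the circle and on the line. They are strictly positive and continuous. At a fixed time, $\cZ^\infty(t,x)$ has finite moments of all positive and negative orders (for the latter see \cite{CG}, and \cite{MN} for the original result on an interval). These are bounded for $t\le T+1$ by Jensen's inequality, since $\cZ^\infty(t,x)$ has the law of the conditional expectation of $\cZ^\infty(T+1,x)$ given the noise after time $T+1-t$.

If the two noises agree on $[x-R,x+R]$, where $R\le L/2$, then Burkholder's inequality in the mild equations and Gronwall's lemma with weight $e^{-|y-x|}$ give
\begin{equation}\label{local}
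\|\cZ^0(t,x)-\cZ^\infty(t,x)\|_{(q)}\le C_qe^{-R},\qquad t\le T+1 .
\end{equation}
Since $L\ge\d^{-2}$, the stated bound follows for $\cZ^0$.

For $m>0$, truncate the logarithm in \eqref{SHE} at $\pm\Lambda e^t$, with $\Lambda>0$. The coefficients are then Lipschitz. By the comparison principle (ordered Lipschitz drifts give ordered solutions, see \cite{DP}), the solution lies between
\begin{equation}\label{compare}
\cZ^0\exp\big(\pm m\Lambda(e^t-1)\big).
\end{equation}
As $m\le1$, the truncation is inactive on the event $\{\sup|\log\cZ^0|<\Lambda\}$. This gives existence, uniqueness and the bound.
\end{proof}

\paragraph{Logarithmic coordinates.}
Let $\ell=2\pi/\sigma$ and $\T=\R/\ell\Z$, with distance $|x-y|$. Frequencies belong to $\sigma\Z$. We use the same letter for a Fourier multiplier and its kernel, and define the following multipliers by their symbols:
\[
P:\ e^{-|k|},\qquad \cP:\ (1+\sgn k)e^{-|k|},\qquad \mathbf H:\ i\sgn k,\qquad J:\ \int_0^1e^{-u|k|}du .
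\]
The kernels $P$ and $J$ are probability densities bounded by $C|x|^{-2}$. The operator $\cL=J\partial_x^2$ has symbol $-\omega(k)$, where $\omega(k)=|k|(1-e^{-|k|})$. Let $S_u=e^{u\cL}$ and $G_u=e^{u\partial_x^2}$. Then $\|S_u\|_1\le C$, and for $1\le u\le t_*$ and $n=0,1,2$,
\begin{equation}\label{kernel}
\begin{gathered}
\|\partial^nS_u\|_1\le Cu^{-n/2},\qquad\|\partial^nS_u\|_2\le Cu^{-n/2-1/4},\\
\|S_u-G_u\|_1\le Cu^{-1/2},\qquad\|S_uP-G_u\|_2\le Cu^{-3/4}.
\end{gathered}
\end{equation}
These bounds follow from Plancherel's identity, and from the fact that the kernel of a symbol $\mu$ has $L^1$ norm at most $C(\|\mu\|_{L^2(\R)}\|\mu'\|_{L^2(\R)})^{1/2}$.

Write $\Phi(e^{-i\sigma z})=e^{-i\sigma f(z)}$, where $f$ is univalent on the upper half-plane $\H$ and $f(z)-z\to i\cp/\sigma$ as $\im z\to\infty$. This reverses the orientation of the circle, which is harmless by symmetry. Define, on $\T$,
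\[
h(x)=\im f(x+i)-1,\qquad v(x)=f'(x+i)-1=a(x)+ig(x).
\]
Then $g=\partial_xh$ and $a=\mathbf Hg$. The spatial average of $h$ is $\overline h=\cp/\sigma$, and
\begin{equation}\label{Phiprime}
|\Phi'(e^{\sigma-i\sigma x})|=|1+v(x)|\,e^{\sigma h(x)} .
\end{equation}
By the radial Loewner equation, a slit of capacity $c'$ at $y\in\T$ corresponds to the flow, for time $2\pi c'/\sigma^2$, of the vector field $\kappa(z-y)$, where $\kappa(z)=-\ell^{-1}\cot(\pi z/\ell)$. Put $\kappa_y(x)=\kappa(x+i-y)$ and $P_y(x)=P(x-y)$. Then
\begin{equation}\label{kappa}
\im\kappa_y=P_y,\qquad\int\kappa_y\,\varphi(y)\,dy=i\cP\varphi,\qquad
\kappa^2=\frac{\kappa'}\pi-\frac1{\ell^2},\qquad|\partial^n\kappa_y(x)|\le\frac{C_n}{(1+|x-y|)^{n+1}} .
\end{equation}

We run the process in continuous time. Let $A$ be a deterministic function with $A(0)=0$ and $\dot A=1+O(\d^2)$, to be chosen in Proposition \ref{P:CH}, and let $\hat h=h-A(t)$. Set
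\[
w=\d^2|1+v|^{-\alpha}e^{-\alpha\sigma h},\qquad\rho=|1+v|^{-\zeta}e^{-\zeta\sigma\hat h},\qquad r=\rho/w .
\]
A particle with flow time $w(y)$ arrives at $y$ at rate $r(y)\,dy$. By \eqref{Phiprime}, the jump chain is ALE$(\alpha,\eta)$. Let $\tau$ be the minimum of $t_*$ and the first time at which one of the following fails:
\begin{equation}\label{boot}
\|v\|_\infty\le\d^{1-\gamma},\qquad
\sup_{x\ne y}\frac{|h(x)-h(y)|}{|x-y|^{1/2}}\le\d^{1-\gamma},\qquad
\|\hat h\|_\infty\le\frac\gamma5\log\frac1\d .
\end{equation}
All statements about the cluster below refer to times $t\le\tau$. A particle changes the left-hand sides of \eqref{boot} by at most $C\d^2$, so including the time $\tau$ costs nothing. With $\vartheta=\vartheta_t=e^{-\alpha\sigma t}=1+O(\d^\eps)$, we have
\begin{equation}\label{w}
w=\d^2\vartheta\,|1+v|^{-\alpha}\big(1+O(\d^{2+\eps})\big),\qquad r=\d^{-2}\vartheta^{-1}\big(1+O(\d)\big),
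\end{equation}
because $h-t=O(\d^{-2})$ and $|\alpha|\sigma\le\d^{4+\eps}$.

By Koebe's distortion theorem, each derivative of $f$ is bounded on $\{\im z\ge1/2\}$. For a function $j_y(x)$ of two variables, let
\[
\|j\|_*=\sup_{x,y}|j_y(x)|+\sup_x\int|j_y(x)|\,dy+\sup_y\int|j_y(x)|\,dx .
\]
By Schur's test, this dominates the norm of $j$ as an operator on $L^2(\T)$. Taylor's formula along the flow shows that a particle at $y$ changes $h$ by
\begin{equation}\label{jump}
j_y=\sum_{n=1}^3\frac{w(y)^n}{n!}\im\Big[(\kappa_y\partial_x)^{n-1}\big(\kappa_y(1+v)\big)\Big]+O(\d^8),
\end{equation}
where the error and its $x$-derivative are measured in $\|\cdot\|_*$. The main part of the drift of $h$ is therefore
\[
F(v)=\re\big[(1+v)\,\cP|1+v|^{-1}\big]=1+F_1+F_2+\cdots,
\]
where $F_n$ is homogeneous of degree $n$ in $(a,g)$. Using $\cP a=Pv$ and $|1+v|^{-1}=1-a+a^2-\frac12g^2+\cdots$, we find
\begin{equation}\label{F2}
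F_1=a-Pa=\cL h,\qquad F_2=P\big(a^2-\tfrac12g^2\big)-aPa+gPg .
\end{equation}

\paragraph{Forms.}
A \emph{form} of degree $n$ is a multilinear map
\[
Q(g_1,\dots,g_n)(x)=\int_{\T^n}\prod_ig_i(x+y_i)\,\mu(dy).
\]
Its norm $\|Q\|$ is the total variation of $\mu$, and its symbol is $\hat Q(k)=\int e^{ik\cdot y}\mu(dy)$. We write $Q(g)=Q(g,\dots,g)$ and symmetrise when needed. The norm is submultiplicative under products, compositions and multiplication of symbols. A \emph{polynomial} is a finite sum of forms, and its norm is the sum of their norms.

Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\Pi_K$ have symbol $\chi(k/K)$. Then $\|\Pi_K\|\le C$ and $\|\mathbf H\Pi_K\|\le C\log(2+K\ell)$, while $\partial_x\Pi_K$, $(P-1)\Pi_K$ and $(J-1)\Pi_K$ have norm at most $CK$. Fix powers of two $K_-\asymp\d^{3/4}$ and $K_+\asymp\log^2(1/\d)$.

Since $f'$ is bounded at height $1/2$, the Fourier coefficients of $v$ are at most $Ce^{-|k|/2}$. So replacing $g$ by $\Pi_{K_+}g$ in any Taylor coefficient causes an error smaller than every power of $\d$, and we do this without comment. In this way $a$, the derivatives of $v$, and the $F_n$ become forms in $g$ of norm $O(1)$. In particular, \eqref{w} and \eqref{jump} give
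\begin{equation}\label{first}
\int r(y)j_y\,dy=1+\cL h+F_2(g)+O(\d^3),\qquad\|j_y-\d^2\vartheta P_y\|_*\lesssim\d^3,
\end{equation}
and both estimates may be differentiated in $x$.

Call a function $U$ \emph{regular} if $\|U\|_\infty\lesssim1$ and $\|\Pi_KU\|_\infty\lesssim K^{1/2}$ for all $K>0$. By \eqref{boot}, the rescaled slope $U_t=g_t/\d$ is regular.

\paragraph{The noise.}
Construct the particles from a unit Poisson process $\cN$ of points $(t,y,u)\in\R_+\times\T\times\R_+$, keeping those with $u\le r_{t-}(y)$. Let $\cM(dt,dy)$ be $\d\sqrt{\vartheta_t}$ times the compensated point process of particles, stopped at $\tau$. Define $\cM^0$ in the same way from the points with $u\le\d^{-2}\vartheta_t^{-1}$, without stopping. For predictable $\varphi$, Burkholder's inequality for jump martingales and \eqref{w} give
\begin{align}
\Big\|\int\varphi\,d\cM\Big\|_{(q)}+\Big\|\int\varphi\,d\cM^0\Big\|_{(q)}&\le C_q\big\|\,\|\varphi\|_2+\d\|\varphi\|_\infty\big\|_{(q)},\label{BDG}\\
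\Big\|\int1_{\{s\le\tau\}}\varphi\,d(\cM-\cM^0)\Big\|_{(q)}&\lesssim\big\|\,\d^{1/2}\|\varphi\|_2+\d\|\varphi\|_\infty\big\|_{(q)},\label{thin}
\end{align}
where the inner norms are taken in space-time.

Cut space-time into cells of duration $\d^{4/5}$ and width $\asymp\d^{2/5}$, and write $\bar s$ for the start of the time step containing $s$. A Poisson variable of large mean can be coupled with a Gaussian variable of the same mean and variance so that all $L^q$ norms of the difference are at most logarithmic in the mean \cite{KMT}. Doing this independently in each cell, we construct a white noise $W$ such that $\cM^0-W$ gives the cells independent centred masses of size $O(\d)$ in $L^q(\P)$.

Cells have area $\asymp\d^{6/5}$. Suppose that $\varphi$ is constant on each cell, with a value determined by earlier time steps, and that $|\varphi|\le\varphi^*$ with $\varphi^*$ deterministic. Then Burkholder's inequality gives
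\begin{equation}\label{cell}
\Big\|\int\varphi\,d(\cM^0-W)\Big\|_{(q)}\lesssim\d^{2/5}\|\varphi^*\|_2 .
\end{equation}
Integrals against $\cN$ refer to the filtration generated by both noises up to time $\bar s$ together with $\cN$ up to time $s$. Integrals against $W$ refer to the analogous filtration for $W$.

Define the Gaussian field
\[
X_t=\int_0^t\sqrt{\vartheta_s}\;\partial_xS_{t-s}P\,dW_s .
\]
It is stationary in space, has no zero mode, and has spectral density at most $Ck^2e^{-2|k|}/\omega(k)\le Ce^{-|k|}$. Hence, by Gaussian tail bounds, $X_t$ is regular and $\|X_t\|_\infty\le\d^{-\gamma/4}$ for all $t\le t_*$, both w.o.p.\ and in every $L^q(\P)$.

\begin{lemma}\label{L:avg}
If $Q$ is a polynomial of degree at most $4$ and $\varphi\in L^2(\T)$, then
\[
\Big\|\int\varphi(x)\big(Q(X_t)-\E Q(X_t)\big)(x)\,dx\Big\|_{(q)}\lesssim\|Q\|\,\|\varphi\|_2 .
\]
\end{lemma}

\begin{proof}
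By hypercontractivity and Minkowski's inequality, it is enough to take $q=2$ and $Q(X)(x)=\prod_iX(x+y_i)$. The covariance function of $X_t$ is bounded, and its $L^1$ norm is at most $C\int_0^t\|\partial^2P^2S_{2u}\|_1du\lesssim1$. By Wick's formula, the covariance of $Q(X)(x)$ and $Q(X)(x')$ is bounded by a sum of boundedly many translates of its absolute value, evaluated at $x-x'$. Young's inequality concludes.
\end{proof}

\begin{prop}[The slope is nearly Gaussian]\label{P:lin}
W.o.p., $\sup_{t\le\tau}\|U_t-X_t\|_\infty\lesssim\d^{2/5}$.
\end{prop}

\begin{proof}
Put $Y=U-X$. Fix $(t,x)$, let $t_0=\max(0,t-\d^{-8/5})$, and apply Duhamel's formula on $[t_0,t]$, on the event $\{t\le\tau\}$.

By \eqref{first}, \eqref{BDG} and \eqref{kernel}, the martingale term for $U$ equals $\int\varphi\,d\cM+O(\d)$ in $L^q(\P)$, where
\[
\varphi_s(y)=1_{[t_0,t]}(s)\sqrt{\vartheta_s}\,(\partial S_{t-s}P)(x-y).
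\]
The martingale term for $X$ is $\int\varphi\,dW$. The function $\varphi$ is bounded in $L^2\cap L^\infty$. It is within $C\d^{2/5}$ in $L^2$ of its cell averages, by Poincar\'e's inequality and because the two incomplete time steps contribute at most $C(\d^{4/5})^{1/2}$. So by \eqref{BDG}--\eqref{cell} the two martingale terms differ by $O(\d^{2/5})$.

By \eqref{first}, the nonlinear drift contributes $O(\d)$ over the times $s\ge t-1$, and its remainder contributes $O(\d^2\d^{-4/5})$ over the earlier times. Thus, with the integral omitted if $t\le1$,
\[
Y_t=S_{t-t_0}Y_{t_0}+\d\int_{t_0}^{t-1}\partial S_{t-s}F_2(U_s)\,ds+O(\d^{2/5}).
\]
By \eqref{kernel}, $\|S_u(\Pi_K-\Pi_{K/2})\|\le C\min(1,K^{-1}u^{-1/2})$. Summing over dyadic $K$ shows that $S_u$ maps a regular function to one of size $O(u^{-1/4})$. So the first term is $O(\d^{2/5})$; it vanishes if $t_0=0$.

In the integral, $F_2(U)=F_2(X)+O(\|Y\|_\infty)$, and $\partial S_uF_2(X)=O(u^{-3/4})$ in $L^q(\P)$ by Lemma \ref{L:avg}. We conclude that w.o.p.
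\[
\sup_{t\le\tau}\|Y_t\|_\infty\lesssim\d^{2/5}+\d^{3/5}+\d^{1/5}\sup_{t\le\tau}\|Y_t\|_\infty ,
\]
and the last term can be absorbed on the left.
\end{proof}

We now come to the main step. Let $\cG$ be the generator of the process, including the derivative in $t$.

\begin{prop}[Corrected Cole--Hopf transform]\label{P:CH}
There are deterministic polynomials $B$, $Q$ and $\cD_t$ of degree at most $4$, and a choice of $A$, such that $Z=\exp(\frac12\hat h+B(g))$ has the following properties for $t\le\tau$.
\begin{enumerate}
\item[(a)] The functions $B(g)$, $\partial_xB(g)$ and $\cG Z-\cL Z$ are $O(\d^2)$. A particle at $y$ multiplies $Z$ by $e^{\jj_y}$, where $\|e^{\jj_y}-1-\frac12\d^2\vartheta P_y\|_*\lesssim\d^3$.
\item[(b)] There are $\cE_0=O(\d^{4+\eps})$ and $\cE_1=O(\d^{2+\eps})$ such that
\[
\cG Z=\cL Z-\sigma Z\log Z+\d^4Z\big(\cD_t(U)-\E\cD_t(X_t)\big)+\d^2\partial_x\big(ZQ(U)\big)+\cE_0+\partial_x\cE_1 .
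\]
\item[(c)] We have $\|Q\|\lesssim1$, $\E Q(X_t)=0$ and $\|\cD_t\|\lesssim\d^{-3/4}$. For regular $U$ and $\tilde U$,
\[
\cD_t(U)\lesssim1,\qquad\cD_t(U)-\cD_t(\tilde U)\lesssim\d^{-3/8}\|U-\tilde U\|_\infty .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For a polynomial $B$ in the slope, write $DB[\varphi]=\frac d{du}B(g+u\varphi')|_{u=0}$ for its derivative when the \emph{height} moves in the direction $\varphi$, and similarly $D^iB$. For a form $R_n$ of degree $n\in\{2,3\}$ and dyadic $K\le K_+$, let $B_{n,K}$ be the form with symbol
\begin{equation}\label{Bdef}
\hat R_n(k_1,\dots,k_n)\,\frac{\prod_i\chi(k_i/K)-\prod_i\chi(2k_i/K)}{\omega(k_1)+\dots+\omega(k_n)} .
\end{equation}
It vanishes for $K<\sigma/2$, so there are only logarithmically many scales. The fraction is supported where $K/2\le\max|k_i|\le2K$, and it is the symbol of a form of norm $O(K^{-2})$. To see this, rescale by $K$, and use that $\omega$ is $C^2$ and that functions in $H^2(\R^n)$ have integrable Fourier transform for $n\le3$. By construction,
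\begin{equation}\label{homol}
DB_{n,K}[\cL h]=-R_n(\Pi_Kg)+R_n(\Pi_{K/2}g).
\end{equation}
We take $B=B_2+B_3$, where
\begin{align*}
R_2&=\tfrac12F_2-\tfrac14gJg,&B_2&=\sum_{K\le K_+}B_{2,K},\\
R_3&=\tfrac12F_3+DB_2[F_2]-\tfrac12(\partial_xB_2)\,Jg,&B_3&=\sum_{K_-<K\le K_+}B_{3,K}.
\end{align*}
The factor $\frac12$ in the definition of $Z$ makes $R_2$ vanish at zero frequency. Indeed, by \eqref{F2},
\[
R_2=\tfrac12\Big[(P-1)\big(a^2-\tfrac12g^2\big)-a(P-1)a+g(P-1)g\Big]-\tfrac14g(J-1)g .
\]
Hence $\|B_{2,K}\|\lesssim K^{-1}$. Differentiating an argument or the output of $B_{n,K}$ gains a factor $K$. It follows that $\|R_3\|\lesssim1$, and so $\|B_{3,K}\|\lesssim K^{-2}$. Each argument of $B_{n,K}$ equal to $g$ contributes $\|\Pi_{2K}g\|_\infty\lesssim\d K^{1/2}$. Summing over $K$ we obtain, for $n=2,3$ and $1\le i\le n$,
\begin{equation}\label{Bbound}
\begin{gathered}
B_2\lesssim\d^2,\qquad B_3\lesssim\d^3K_-^{-1/2}\le\d^2,\qquad\partial_xB_n,\ \partial_x^2B_n\lesssim\d^n,\\
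\|D^iB_n[\varphi_1,\dots,\varphi_i]\|_\infty\lesssim\d^{n-i}\prod_l\|\varphi_l\|_\infty .
\end{gathered}
\end{equation}
By translation invariance, the last bound also holds for $\|\cdot\|_*$. The jump of $\log Z$ is
\[
\jj_y=\tfrac12j_y+B(g+\partial_xj_y)-B(g),
\]
so the estimate on jumps in (a) follows from \eqref{first}. We also record that
\begin{equation}\label{Zreg}
Z,\ Z^{-1}\le2\d^{-\gamma/10},\qquad Z(x)-Z(y)\lesssim\d\,|x-y|^{1/2}.
\end{equation}

Since $\cL=\partial_xJ\partial_x$, we have the exact identity $\cG Z=\cL Z+\partial_x\cQ+Z\cR$, where
\begin{align*}
\cQ&=\tfrac12ZJg-J\partial_xZ,\\
\cR&=\int r(y)\big(e^{\jj_y}-1\big)dy-\tfrac12\dot A-\tfrac12\cL h-\tfrac12\big(\tfrac12g+\partial_xB\big)Jg .
\end{align*}
We first treat $\cQ$. Write $\partial_xZ=Z(\frac12g+\partial_xB)$, expand $Z(x+y)/Z(x)$ to first order, and use $\int J(y)|y|\,dy\lesssim1$. This gives $\cQ=ZQ(g)+O(\d^3)$, with
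\[
Q(g)(x)=-\frac14\int J(y)\big(h(x+y)-h(x)\big)g(x+y)\,dy-J\partial_xB_2(x).
\]
This is a quadratic form in $g$ of norm $O(1)$. It changes sign under the reflection $h(x)\mapsto h(-x)$, so $\E Q(X_t)=0$. Similarly, $\partial_x\cQ=\frac12\big(ZJg'-J(Zg')\big)+O(\d^2)=O(\d^2)$.

Next we expand $\cR$. Put $\beta=(1-\zeta)/\d^2$, so that $\beta=\alpha\nu+O(\d^\eps)$ and
\[
\rho=|1+v|^{-1+\beta\d^2}\big(1-\sigma\hat h+O(\d^6)\big).
\]
After inserting \eqref{jump} and expanding $e^{\jj_y}$, each term of the integral carries a factor $rw^n=\rho w^{n-1}$ with $n\ge1$. The error in the formula \eqref{w} for $w$ enters only when $n\ge2$, and contributes $O(\d^{4+\eps})$. The term $\sigma\hat h$ contributes $-\frac12\sigma P\hat h+O(\d^5)=-\sigma\log Z+O(\d^5)$.

Expand what remains in powers of $\d^2$ and $g$, treating $\beta$ and $\vartheta$ as coefficients. Say that $\d^{2i}$ times a form of degree $n$ has \emph{order} $2i+n$. By \eqref{kappa} and \eqref{Bbound}, the terms of order at least $5$ and the Taylor remainders are $O(\d^5)$. The other terms are as follows.
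\begin{itemize}
\item The term of order $0$ is $\frac12$, and the terms of order $1$ cancel.
\item At order $2$ we get a deterministic constant $\d^2d_t$, with $d_t\lesssim1$, together with $R_2+DB_2[\cL h]$. The latter is negligible by \eqref{homol}.
\item At order $3$ the cubic terms are $R_3+DB_3[\cL h]$. By \eqref{homol} they reduce to $R_3(\Pi_{K_-}g)\lesssim\d^3K_-^{3/2}\lesssim\d^{4+1/8}$. There is also a linear term, which we write as $\d^2Ma$, with $M$ a multiplier of norm $O(1)$.
\item The terms of order $4$ add up to $\d^4\cD^0_t(U)$, for a polynomial $\cD^0_t$ which does not depend on $A$.
\end{itemize}
Each term of $\cD^0_t$ has norm $O(1)$, except those containing $DB_3$ or $\partial_xB_3$. These have the shape
\[
\sum_{K_-<K\le K_+}K^{-1}Q_K(\Pi_{2K}U,\Pi_{2K}U,U,\dots,U),\qquad\|Q_K\|\lesssim1 .
\]
Hence $\cD^0_t$ satisfies the bounds in (c), as $K_-^{-1}\asymp\d^{-3/4}$.

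It remains to deal with $\d^2Ma$, which is a priori of size $\d^3$. This is where the relation between $\alpha$ and $\eta$ in \eqref{H} is used.

\begin{lemma}\label{L:cancel}
For dyadic $K$, let $K'=\max(K,\d^\eps)$. Then $\|M(\Pi_K-\Pi_{K/2})\|\lesssim K'$.
\end{lemma}

\begin{proof}
We may assume that $K\le1$. Let $\Gamma(\varphi,\psi)=\frac18\varphi\psi+B_2(\varphi',\psi')$. Up to terms of degree at least $2$ in $g$, the part of $e^{\jj}-1$ which is quadratic in $j$ is $\Gamma(j,j)+jB_2(g,j')+3B_3(g,j',j')$. Therefore
\begin{equation}\label{M}
Ma=\frac\beta2Pa-\frac{(1+\alpha)\vartheta}{8\pi}Pa''+\vartheta\,(I_1+I_2+I_3),
\end{equation}
where
\begin{gather*}
I_1=\int\Big[2\Gamma\big(P_y,\im(\kappa_yv)\big)-(1+\alpha)a(y)\Gamma(P_y,P_y)\Big]dy,\\
I_2=\int P_y\,B_2(g,P_y')\,dy,\qquad I_3=3\int B_3(g,P_y',P_y')\,dy .
\end{gather*}
The second term of \eqref{M} comes from $n=2$ in \eqref{jump} and the identity $\kappa\kappa'=\kappa''/(2\pi)$. We have moved a term containing $\int\kappa_y^2dy=-1/\ell$ into the $O(\d^5)$ error.

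Read $\im(\kappa_yv)$ as $a\im\kappa_y+g\re\kappa_y$, and take $a=e^{ikx}$, so that $g=-i\sgn(k)e^{ikx}$. By Parseval's identity, the symbol of $I_1+I_2+I_3$ is $\ell^{-1}\sum_{p\in\sigma\Z}\mu(p,k)$, where
\begin{align*}
\mu(p,k)={}&2e^{-2|p|}\big(1+\sgn(pk)\big)\hat\Gamma(-p,p+k)-(1+\alpha)e^{-|p|-|k-p|}\,\hat\Gamma(p,k-p)\\
&+\sgn(k)\,e^{-2|p|}\big(p\,\hat B_2(k,p)-3ip^2\hat B_3(k,p,-p)\big).
\end{align*}
For fixed $p$, the multiplier $\mu(p,\cdot)$ composed with $\Pi_K-\Pi_{K/2}$ has norm $O(1)$. So the frequencies $|p|<8K'$ contribute $O(K')$, and we discard them. Let $M_*(k)$ be the symbol of what is left of \eqref{M}. Our formulas define it for all real $k\ne0$.

\emph{Smoothness of $M_*$.} Let $|p|\ge8K'$ and $0<k\le2K$. None of $k,\pm p,k\pm p$ changes sign in this range, so $\mu(p,\cdot)$ is smooth there. The cutoff at $K_-$ is inactive. The cutoff at $K_+$ is smooth, and affects only frequencies whose contribution is negligible. The symbol $\hat R_3$ is the symmetrisation of
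\[
\tfrac12\hat F_3+2i(k_2+k_3)\hat B_2(k_1,k_2+k_3)\hat F_2(k_2,k_3)-\tfrac i2(k_1+k_2)\hat B_2(k_1,k_2)\hat J(k_3).
\]
At a permutation of $(k,p,-p)$, the terms whose prefactor is $p-p$ vanish identically. In all other occurrences of $\hat B_2$, here and in $\mu$, the larger argument is comparable to $|p|$. By \eqref{Bdef} and the formula for $R_2$, these satisfy $\hat B_2\lesssim|p|^{-1}$ and $\partial_k\hat B_2\lesssim p^{-2}$. Hence $\hat R_3\lesssim1$ and $\partial_k\hat R_3\lesssim|p|^{-1}$, and the same two bounds hold for $p^2/(\omega(k)+2\omega(p))$. Altogether $\partial_k\mu(p,k)\lesssim e^{-|p|}/|p|$. Summing over $p$ gives $M_*'\lesssim1$ on $(0,2K]$.

\emph{The value at zero.} By reflection symmetry, $\mu(-p,-k)=\mu(p,k)$, so $M_*$ is even. Thus $M_*(0+)$ is the average of the two one-sided limits at $0$. These correspond to the constant inputs $(a,g)=(1,\mp i)$, and so their average corresponds to $(a,g)=(1,0)$. Inserting this input into a form amounts to adding a real constant $u$ to $a$ and applying $\partial_u$ at $u=0$.

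For a quadratic form $R$, write
\[
\langle R\rangle=\frac1{2\pi}\int_\R\frac{p^2e^{-2|p|}}{2\omega(p)}\,\hat R(p,-p)\,dp .
\]
We replace our sums over $p$ by such integrals, at a cost $O(K')$. We have $\langle aPa\rangle=\langle gPg\rangle$ and
\[
\langle a^2\rangle=\langle g^2\rangle=\frac1{2\pi}\int_0^\infty\frac{pe^{-2p}}{1-e^{-p}}\,dp=\frac1{2\pi}\sum_{n\ge2}\frac1{n^2}=2\nu .
\]
Therefore
\[
\langle F_2\rangle=\nu,\qquad\langle gJg\rangle=\frac1{4\pi},\qquad\langle R_2\rangle=\frac\nu2-\frac1{16\pi}.
\]
Also $\int P_y^2\,dy$ becomes $\frac1{2\pi}$, so that $\int\Gamma(P_y,P_y)\,dy$ becomes $\frac1{16\pi}+\langle R_2\rangle=\frac\nu2$. Hence $I_1$ contributes $(1-\alpha)\nu/2$.

The functional $F$ satisfies $F(u+v)=F(v/(1+u))$, which gives $\partial_uF_{n+1}=-nF_n$. Thus $\partial_uR_2=-\frac12\cL h$, and $\partial_uB_2=\frac12h$ at nonzero frequencies. So $B_2(g,P_y')$ becomes $\frac14P_y$, and $I_2$ contributes $\frac1{8\pi}$.

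Finally, $I_3$ contributes $\langle\partial_uR_3\rangle$. In $\partial_u(DB_2[F_2])$, the part in which $F_2$ receives the frequencies $p$ and $-p$ vanishes, as noted above. The other part is $DB_2[-\cL h]=R_2$. So $I_3$ contributes
\[
-\langle F_2\rangle+\langle R_2\rangle-\tfrac14\langle gJg\rangle=-\frac\nu2-\frac1{8\pi}.
\]
The three contributions add up to $-\alpha\nu/2$, and therefore
\[
M_*(0+)=\tfrac12(\beta-\vartheta\alpha\nu)+O(K')=O(K').
\]
We have shown that $|M_*|+K|M_*'|\lesssim K'$ for $0<|k|\le2K$. The $L^1$ estimate stated after \eqref{kernel} now proves the lemma.
\end{proof}

We return to the proposition. Write $Ma=\sum_K\partial_xb_K$, with $b_K=M(\Pi_K-\Pi_{K/2})\mathbf Hh$. For $K\le\d^\eps$, the lemma and \eqref{boot} give
\[
b_K\lesssim\d^\eps\min(1,\d K^{-1/2}),\qquad\partial_xb_K\lesssim\d^{1+\eps}K^{1/2}.
\]
By \eqref{Zreg}, $\partial_x\Pi_KZ\lesssim\d K^{1/2}$ and $Z-\Pi_KZ\lesssim\d K^{-1/2}$. Hence
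\[
Z\partial_xb_K=\partial_x(b_K\Pi_KZ)-b_K\,\partial_x\Pi_KZ+(Z-\Pi_KZ)\partial_xb_K=\partial_x\big(O(\d^\eps)\big)+O(\d^{2+\eps}).
\]
On the other hand, the lemma shows that $b(g)=\sum_{K>\d^\eps}b_K$ is a linear form in $g$ of norm $O(1)$, and
\[
Z\partial_xb=\partial_x(Zb)-\tfrac12Zg\,b+O(\d^3),\qquad Zb=O(\d).
\]
After multiplication by $\d^2$, all these terms go into $\cE_0+\partial_x\cE_1$, except $-\frac12\d^2Zg\,b$. We set
\[
\cD_t(U)=\cD^0_t(U)-\tfrac12U\,b(U),\qquad\dot A=1+2\d^2d_t+2\d^4\,\E\cD_t(X_t).
\]
Then (b) and (c) hold. Since $X_t$ is regular in every $L^q(\P)$, we have $\E\cD_t(X_t)\lesssim1$, so $\dot A=1+O(\d^2)$ as required. Finally $\cR=O(\d^3)$ and $\partial_x\cQ=O(\d^2)$, which completes (a).
\end{proof}

Let $\xi$ be the white noise on $\R_+\times\R/L\Z$ obtained from $W$ by measuring time in units of $\d^{-4}$ and space in units of $\d^{-2}$. Let $\cZ$ be the corresponding solution of \eqref{SHE}.

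\begin{prop}[Comparison with the heat equation]\label{P:comp}
W.o.p., for all $t\le\tau$, all $x$, and all $x'$ with $|x-x'|\ge1$,
\[
Z_t(x)-\cZ(\d^4t,\d^2x)\lesssim\d^\eps,\qquad|h_t(x)-h_t(x')|\le\d^{1-\gamma/2}|x-x'|^{1/2}.
\]
\end{prop}

\begin{proof}
For $t\le\tau$, Duhamel's formula reads
\begin{equation}\label{mild}
Z_t=1-\sigma\int_0^tS_{t-s}(Z_s\log Z_s)\,ds+\cI_t+E_t .
\end{equation}
Here $E_t$ is the contribution of the last four terms in Proposition \ref{P:CH}(b), and
\[
\cI_t(x)=\int\varphi^{t,x}\,d\cM,\qquad
\varphi^{t,x}_s(y)=\frac{1_{\{s\le t\}}}{\d\sqrt{\vartheta_s}}\,S_{t-s}\big[Z_{s-}(e^{\jj_y}-1)\big](x).
\]

\emph{The error term.} We claim that w.o.p., for $|x-x'|\ge1$,
\begin{equation}\label{E}
E_t\lesssim\d^\eps,\qquad E_t(x)-E_t(x')\lesssim\d^2|x-x'| .
\end{equation}
Time lags $u=t-s\le1$ contribute $O(\d^2)$, by Proposition \ref{P:CH}(a). For $u\ge1$ the source has the form $O(\d^4)+\partial_x(O(\d^2))$, so the second bound follows from \eqref{kernel}.

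For the first bound, $\cE_0$ and $\cE_1$ contribute $O(\d^\eps)$. By Propositions \ref{P:lin} and \ref{P:CH}(c), replacing $U$ by $X$ in $\cD_s$ and $Q$ costs $O(\d^{2/5-3/8})=O(\d^{1/40})$. Now let $\Xi$ be either $\cD_s(X_s)-\E\cD_s(X_s)$ or $Q(X_s)$, and let $K=\d^{7/4}$. By Lemma \ref{L:avg}, w.o.p.
\[
\Xi\lesssim1,\qquad\Pi_K\Xi\lesssim\d^{-3/4}K^{1/2}=\d^{1/8}.
\]
For $n=0,1$, put $\psi=Z_s\,\partial^nS_u(x-\cdot)$. By \eqref{kernel} and \eqref{Zreg},
\[
\|\psi\|_1\lesssim u^{-n/2},\qquad\|\psi-\Pi_K\psi\|_1\lesssim u^{-n/2}\big(\d K^{-1/2}+K^{-1}u^{-1/2}\big).
\]
Writing $\int\psi\,\Xi=\int\psi\,\Pi_K\Xi+\int(\psi-\Pi_K\psi)\,\Xi$, we get
\[
\partial^nS_u(Z_s\Xi)\lesssim u^{-n/2}\big(\d^{1/8}+\d^{-7/4}u^{-1/2}\big).
\]
Multiplying by $\d^{4-2n}$ and integrating over $1\le u\le t_*$ gives $O(\d^{1/8})$. This proves \eqref{E}.

\emph{Spatial increments.} Let $d=|x-x'|\ge1$. In this step we keep track of the powers of $\d^{-\gamma}$. The geometric mean of the two bounds in \eqref{E} shows that the increment of $E_t$ is at most $\d\sqrt d$. The integral term in \eqref{mild} is bounded by $C\d^{-\gamma/10}\log(1/\d)$, and its increment is bounded by $\d^2d$ times this quantity. So its increment is at most $\d^{1-\gamma/5}\sqrt d$.

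For the martingale term, we have $\|e^{\jj}-1\|_*\le C\d^2$ and
\[
\int_1^\infty\|S_u(\cdot+d)-S_u\|_2^2\,du\le\frac1\ell\sum_{k\ne0}\min(4,k^2d^2)\frac{e^{-2\omega(k)}}{2\omega(k)}\le Cd .
\]
We use Schur's test for lags $u\ge1$, and Minkowski's inequality with $\|S_u\|_1\le C$ for $u\le1$. Then \eqref{BDG} gives $\|\cI_t(x)-\cI_t(x')\|_{(q)}\le C_q\d^{1-\gamma/10}\sqrt d$. Hence w.o.p.\ $|Z_t(x)-Z_t(x')|\le C\d^{1-\gamma/5}\sqrt d$. Taking logarithms costs a factor $2\d^{-\gamma/10}$, and $B=O(\d^2)$. This proves the second assertion.

\emph{Replacing the noise.} Let $t$ be a multiple of $\d^{4/5}$. By Proposition \ref{P:CH}(a) and \eqref{Zreg},
\[
Z(\cdot)\big(e^{\jj_y}-1\big)=\tfrac12\d^2\vartheta\,Z(y)P_y+O(\d^3)\qquad\text{in }\|\cdot\|_* .
\]
So for $u=t-s\ge1$, \eqref{kernel} gives
\[
\big\|\varphi^{t,x}_s-\tfrac\d2G_u(x-\cdot)Z_{s-}\big\|_{L^2(\T)}\lesssim\d\big(\d^\eps u^{-1/4}+u^{-3/4}\big).
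\]
The space-time $L^2$ norm of this error is $O(\d^\eps)$. Lags $u\le1$ contribute $O(\d)$ to the $L^2$ norm of either function, and we drop them while changing the noise.

W.o.p.\ $Z_s-Z_{\bar s}\lesssim\d^{4/5}$ for all $s\le\tau$. Indeed, the sum of $|\jj_y(x)|$ over the particles of one time step has compensator $O(\d^{4/5})$, and smaller fluctuations by \eqref{BDG}. Together with \eqref{Zreg}, this allows us to freeze $G_u(x-y)Z_{s-}(y)$ on each cell, evaluating $Z$ at time $\bar s$, at a cost $O(\d^{2/5})$. We then apply \eqref{thin} and \eqref{cell}, and undo the freezing of $G$ and of the space variable. The result is that, in $L^q(\P)$ on the event $\{t\le\tau\}$,
\begin{equation}\label{I}
\cI_t(x)=\frac\d2\int_0^t\!\int1_{\{\bar s<\tau\}}G_{t-s}(x-y)Z_{\bar s}(y)\,W(ds,dy)+O(\d^\eps).
\end{equation}
In the integral in \eqref{mild} we may likewise replace $S_{t-s}$ by $G_{t-s}$ and $Z_s$ by $Z_{\bar s}$.

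\emph{Comparison.} Let $\Lambda=\gamma\log(1/\d)$, and let $\Psi(z)$ be $z$ times the truncation of $\log|z|$ at $\pm\Lambda$. Then $\Psi$ is $(\Lambda+1)$-Lipschitz, and $\Psi(Z)=Z\log Z$. Let $V$ solve
\[
V_t=1-\sigma\int_0^tG_{t-s}\Psi(V_s)\,ds+\frac\d2\int_0^tG_{t-s}(V_s\,dW_s).
\]
By scaling and Lemma \ref{L:SHE}, w.o.p.\ $V_t(x)=\cZ(\d^4t,\d^2x)$ for all $t\le t_*$. The usual moment estimates give
\begin{equation}\label{Vreg}
\|V_t(x)\|_{(q)}\lesssim1,\qquad\|V_t(x)-V_s(y)\|_{(q)}\lesssim\d\big(|t-s|^{1/4}+|x-y|^{1/2}\big).
\end{equation}
Put $\Delta(t)=\sup_x\|(Z_t-V_t)(x)1_{\{t\le\tau\}}\|_{(q)}$. On $\{t\le\tau\}$ we may insert $1_{\{\bar s<\tau\}}$ in the integrals defining $V_t$, by locality of stochastic integrals. Subtracting from \eqref{mild}, and using \eqref{E}, \eqref{I} and \eqref{Vreg}, we get for multiples $t$ of $\d^{4/5}$
\[
\Delta(t)\le O(\d^\eps)+\d^4(\Lambda+1)\int_0^t\Delta(\bar s)\,ds+C_q\,\d\Big(\int_0^t\frac{\Delta(\bar s)^2}{\sqrt{t-s}}\,ds\Big)^{1/2}.
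\]
Multiply by $e^{-4\Lambda\d^4t}$ and take the supremum over such $t\le t_*$. The last two terms are at most $\frac12+C_q\Lambda^{-1/4}\le\frac34$ times the left-hand side. Since $e^{4\Lambda\d^4t_*}=\d^{-4(T+1)\gamma}$, we obtain $\Delta(t)\lesssim\d^\eps$. The first assertion follows, using again $Z_s-Z_{\bar s}\lesssim\d^{4/5}$.
\end{proof}

We can now remove the stopping time. W.o.p., the following hold at all times $t\le\tau$, including $t=\tau$.
\begin{itemize}
\item By Proposition \ref{P:lin}, $\|g\|_\infty\le2\d^{1-\gamma/4}$. Since $\mathbf H\Pi_{K_+}$ has logarithmic norm, $\|v\|_\infty\le\d^{1-\gamma/2}$.
\item The H\"older seminorm in \eqref{boot} is at most $\d^{1-\gamma/2}$. This follows from the previous point for distances below $1$, and from Proposition \ref{P:comp} for larger distances.
\item By Proposition \ref{P:comp} and Lemma \ref{L:SHE}, $\|\hat h\|_\infty\le\frac\gamma{10}\log(1/\d)$.
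\end{itemize}
All three bounds in \eqref{boot} are strictly improved, so $\tau=t_*$ w.o.p. Taking logarithms in Proposition \ref{P:comp} and subtracting spatial averages, we obtain w.o.p.
\[
h_t(x)-\overline h_t=\cH(\d^4t,\d^2x)-\overline\cH(\d^4t)+O(\d^\eps),\qquad t\le t_*,\ x\in\T .
\]

It remains to count particles. Note that $\ell\d^{-6}=m/c$. By \eqref{w} and \eqref{BDG}, w.o.p.\ the number of particles at time $\d^{-4}t$ is $(m/c)(t+O(\d^\eps))$, uniformly in $t\le T+1$. So for $t\le T$, the cluster with $\lfloor mt/c\rfloor$ particles is present at some time $\d^{-4}(t+O(\d^\eps))$. By \eqref{Vreg} and Lemma \ref{L:SHE}, w.o.p.\ a time shift of size $O(\d^\eps)$ changes $\cH$ by $O(\d^{\eps/4})$. Since $H_c$ is $h-\overline h$ in rescaled variables, Theorem \ref{T:main} follows. \qed

\section{Proof of Theorems \ref{T:line} and \ref{T:geometric}}

We start with Theorem \ref{T:line}. Here $m\le\d^\eps$. By \eqref{compare} with $\Lambda=\log(1/\d)$, w.o.p.\ $\cH$ is uniformly within $o(1)$ of $\cH^0=2\log\cZ^0$. By \eqref{local} and the H\"older estimates, $\cH^0$ converges in law to $\cH^\infty$, locally uniformly.

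It remains to identify the spatial average. Truncate $\cH^0$ at $\pm\log(1/\d)$, which w.o.p.\ changes nothing, and apply \eqref{local} with $R=\sqrt L$. The truncated values at two points more than $2R$ apart are then within any power of $\d$, in $L^2(\P)$, of two independent truncated copies of $\cH^\infty(t,0)$. So the truncated average has variance at most $\d^{1/2}$, and its mean tends to $\E\cH^\infty(t,0)$ uniformly in $t\le T$. Chebyshev's inequality on a time grid of mesh $\d^{1/4}$, together with H\"older continuity in time, gives
\[
\sup_{t\le T}\big|\overline\cH(t)-\E\cH^\infty(t,0)\big|\to0
\]
in probability. With Theorem \ref{T:main}, this proves the stated convergence.

For the last statement, let $\mathsf h$ be the Cole--Hopf solution of $\partial_t\mathsf h=\frac12\partial_x^2\mathsf h+\frac12(\partial_x\mathsf h)^2+\xi$ with $\mathsf h(0,\cdot)=0$. It is known that $2t^{-1/3}(\mathsf h(t,0)+t/24)$ converges to the GOE Tracy--Widom law as $t\to\infty$ \cite{QS,Vir,Wu}. By scaling, $\cH^\infty(t,x)$ has the law of $2\mathsf h(t/32,x/8)$. A diagonal argument completes the proof of Theorem \ref{T:line}.

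\medskip

We turn to Theorem \ref{T:geometric}. We have shown that \eqref{boot} holds w.o.p.\ for all the clusters concerned, and we argue deterministically from there. The estimate on $\Phi_n'$ follows at once from \eqref{Phiprime}, since $\cp=\sigma\overline h$.

Let $y_0=(\log(1/\d))^{-1/2}$. By Koebe's distortion theorem, $|f'-1|\le Cy_0^{-3}$ at height $y_0/2$, while $|f'-1|\le\d^{1/2}$ at height $1$. The three-lines theorem gives
\[
|f'(x+iy)-1|\le Cy_0^{-3}\d^{y_0/4}=Cy_0^{-3}e^{-1/(4y_0)}\le y_0,\qquad y_0\le y\le1 .
\]
Hence the curve $f(\R+iy_0)$ is a graph, and $|f(x+iy_0)-f(x+i)+i|\le2y_0$. Moreover $\re f(x+i)-x=\mathbf H\hat h(x)=O(1)$, and over such a distance $h$ varies by $O(\d)$, which is much smaller than $y_0$. So at each abscissa $x$ the height of the graph is within $Cy_0$ of $h(x)$.

In logarithmic coordinates the cluster is the complement of $f(\H)$, and it lies below this graph. On the other hand, by the Schwarz lemma, each point of the graph is within $2y_0|f'|\le4y_0$ of the cluster. Therefore the highest point of the cluster with abscissa in $[x-1,x+1]$ has height within $Cy_0$ of $h(x)$. This height is $\sigma^{-1}\log\varrho_n$ at the corresponding angle. Subtracting $\overline h=\cp_n/\sigma$ proves the theorem. \qed

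\begin{thebibliography}{99}\small
\bibitem{AC} A.~Adhikari and S.~Chatterjee. An invariance principle for the 1D KPZ equation. \emph{Ann. Probab.} 52, 2024.
\bibitem{BS} N.~Berestycki and V.~Silvestri. Explosive growth for a constrained Hastings--Levitov aggregation model. arXiv:2109.11466.
\bibitem{BG} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{CG} I.~Corwin and P.~Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25, 2020.
\bibitem{DT} A.~Dembo and L.-C.~Tsai. Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang equation. \emph{Comm. Math. Phys.} 341, 2016.
\bibitem{DY} A.~Dembo and K.~Yang. KPZ-type equation from growth driven by a non-Markovian diffusion. arXiv:2311.16095.
\bibitem{DP} C.~Donati-Martin and E.~Pardoux. White noise driven SPDEs with reflection. \emph{Probab. Theory Related Fields} 95, 1993.
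\bibitem{HQ} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6, 2018.
\bibitem{HS} M.~Hairer and H.~Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45, 2017.
\bibitem{HL} M.~B.~Hastings and L.~S.~Levitov. Laplacian growth as one-dimensional turbulence. \emph{Physica D} 116, 1998.
\bibitem{KPZ} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975, and 34, 1976.
\bibitem{KWX} F.~Kong, H.~Wang and W.~Xu. Hairer--Quastel universality for KPZ: polynomial smoothing mechanisms, general nonlinearities and Poisson noise. arXiv:2403.06191.
\bibitem{MN} C.~Mueller and D.~Nualart. Regularity of the density for the stochastic heat equation. \emph{Electron. J. Probab.} 13, 2008.
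\bibitem{NST1} J.~Norris, V.~Silvestri and A.~Turner. Scaling limits for planar aggregation with subcritical fluctuations. \emph{Probab. Theory Related Fields} 185, 2023.
\bibitem{NST2} J.~Norris, V.~Silvestri and A.~Turner. Stability of regularized Hastings--Levitov aggregation in the subcritical regime. arXiv:2105.09185.
\bibitem{NT} J.~Norris and A.~Turner. Hastings--Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316, 2012.
\bibitem{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem{Sha} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38, 1985.
\bibitem{Sil} V.~Silvestri. Fluctuation results for Hastings--Levitov planar growth. \emph{Probab. Theory Related Fields} 167, 2017.
\bibitem{STV} A.~Sola, A.~Turner and F.~Viklund. One-dimensional scaling limits in a planar Laplacian random growth model. \emph{Comm. Math. Phys.} 371, 2019.
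\bibitem{Vir} B.~Vir\'ag. The heat and the landscape I. Preprint, 2020.
\bibitem{Wu} X.~Wu. The KPZ equation and the directed landscape. Preprint, 2023.
\end{thebibliography}

\end{document}
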